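\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\longto}{\longrightarrow}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\Ahat}{\widehat{A}}
\newcommand{\Bhat}{\widehat{B}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}

\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Br}{Br}
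\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[Universal zero-cycles on Brauer--Severi schemes]{Universal zero-cycles on Brauer--Severi schemes over an abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $A$ be a complex abelian variety. We show that $A$ is a direct factor of a product of Jacobians
if and only if its first K\"unneth projector is integrally algebraic,
and if and only if every rationally connected fibration over $A$ has a universal zero-cycle.
For Hodge generic principally polarized $A$, we give a necessary and sufficient condition for an individual Brauer--Severi scheme to have one.
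This closes the gap between two conditions of Voisin, and yields a smooth conic bundle over an abelian fourfold with no universal zero-cycle.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety. A universal zero-cycle on $X$ is a family of zero-cycles parameterized by the Albanese variety $\Alb(X)$
which induces the identity of $\Alb(X)$. If $X$ is a curve, the Poincar\'e divisor is such a family.
Voisin showed that in higher dimension none need exist \cite{voisin-rep}, and Alexandrou gave an example among surfaces \cite{alexandrou}.

Now let $X$ be a Brauer--Severi scheme over an abelian variety $A$, so that $\Alb(X) = A$.
Voisin related the existence problem for such $X$ to two properties of $A$ \cite{voisin-ab}.
If $A$ is a direct factor of a product of Jacobians, then every such $X$ has a universal zero-cycle.
In the other direction, and under a genericity assumption on $A$, she deduced from their existence that $A$ is \emph{split}:
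the K\"unneth projector onto $\rmH_1(A, \Z)$ is the class of an algebraic cycle with integer coefficients.
Direct factors of products of Jacobians are split. This left open whether the converse holds,
and whether there is any Brauer--Severi scheme over an abelian variety without a universal zero-cycle.
Since then, Engel, de Gaay Fortman and Schreieder have disproved the integral Hodge conjecture for one-cycles on abelian varieties \cite{EGFS}.
By \cite{BGF}, their examples fail the first of Voisin's two properties. That alone says nothing about the second.

In this paper, we answer both questions. An abelian variety is split only if it is a direct factor of a product of Jacobians (Corollary \ref{cor:split}).
Both properties are equivalent to the existence of universal zero-cycles on all rationally connected fibrations over $A$,
with no genericity assumption (Corollary \ref{cor:all}).
If $A$ is principally polarized and Hodge generic, we also treat each Brauer--Severi scheme separately.
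It has a universal zero-cycle if and only if the order of its Brauer class is prime to the least $c \geq 1$
such that $c$ times the minimal curve class of $A$ is algebraic (Theorem \ref{thm:generic}).
Combined with \cite{EGFS}, this shows that over a very general principally polarized abelian variety of dimension $4$ or $5$,
a universal zero-cycle exists precisely when the Brauer class has odd order (Corollary \ref{cor:very_general}).

The proofs have two steps. A family of zero-cycles on $X$ gives a self-correspondence of $A$.
If a Brauer class of $A$ dies on $X$, then the action of this correspondence on $\rmH_i(A, \Z)$ for $i \geq 2$ is subject to congruences;
these are worked out in Section \ref{sec:brauer}.
We then apply the Fourier--Mukai transform to the correspondence, and take a Chern class of the result.
The congruences ensure that this Chern class is, up to a harmless correction, a divided power of the class of the Poincar\'e bundle.
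It is represented by curves, whose Jacobians are the ones we are looking for.
The use of Chern classes to produce divided powers goes back to Mattuck's computation for Picard bundles \cite{mattuck}.
The role of the divided powers of the Poincar\'e class for one-cycles was found by Beckmann and de Gaay Fortman \cite{BGF},
following work of Moonen and Polishchuk \cite{MP}.

The second step is formulated as Theorem \ref{thm:criterion} in Section \ref{sec:split}.
Section \ref{sec:divided} contains two lemmas for its proof, which occupies Section \ref{sec:proof}.
The results on universal zero-cycles are stated in Section \ref{sec:obstruction}.

\section{Split abelian varieties} \label{sec:split}

All varieties are defined over $\C$. Homology and cohomology have coefficients in $\Z$ unless others are indicated.
A cohomology class is called \emph{algebraic} if it is the class of an algebraic cycle with integer coefficients.
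For an abelian variety $B$, we denote by $\Hdg^{2i}(B) \subseteq \rmH^{2i}(B)$ the saturated subgroup of Hodge classes, and by $\Bhat = \Pic^0(B)$ the dual of $B$.

Let $A$ be an abelian variety of dimension $g \geq 1$. Every class $z \in \rmH^{2g}(A \times A)$ has a K\"unneth decomposition
\begin{equation*}
  z = \sum_{i=0}^{2g} z_i, \qquad z_i \in \rmH^i(A) \otimes \rmH^{2g-i}(A) \cong \End \rmH_i(A).
\end{equation*}
We write $\delta$ for the class of the diagonal, so $\delta_i$ corresponds to the identity of $\rmH_i(A)$.

A cycle $Z \in \CH^g(A \times A)$ restricts to a zero-cycle $Z_a$ on $\{a\} \times A$ for each $a \in A$.
Adding up the points of $Z_a - Z_0$ in $A$ defines an endomorphism
\begin{equation*}
  u_Z: A \longto A.
\end{equation*}
If $z$ is the class of $Z$, then $u_Z$ acts on $\rmH_1(A)$ by $z_1$; see \cite[Chapter 12]{voisin-book}.

The integers $m$ for which $m \cdot \id_A$ factors through a product of Jacobians form a subgroup of $\Z$.
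It is nonzero by Poincar\'e reducibility, since $A$ is a quotient of a Jacobian.
\begin{definition}
  Let $j(A) \geq 1$ be the generator of this subgroup. Let $s(A) \geq 0$ be the generator of the group of all $m \in \Z$ such that $m \delta_1$ is algebraic.
\end{definition}
Thus $A$ is a direct factor of a product of Jacobians if and only if $j(A) = 1$, and $A$ is split if and only if $s(A) = 1$.
The following construction is the one used in \cite{voisin-ab}.
\begin{lemma} \label{lemma:poincare}
  There are finitely many smooth projective curves $C_k$, morphisms $\iota_k: C_k \to A$, and divisors $D_k$ on $A \times C_k$, such that the cycle
  \begin{equation*}
    Z := \sum_k (\id \times \iota_k)_* D_k
  \end{equation*}
  has class $j(A) \cdot \delta_1$. In particular, $s(A)$ divides $j(A)$.
\end{lemma}
\begin{proof}
  Write $j(A) \cdot \id_A = \sum_k \psi_k \circ \varphi_k$ with homomorphisms $\varphi_k: A \to J(C_k)$ and $\psi_k: J(C_k) \to A$.
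  Choose points $o_k \in C_k$, and put $\iota_k(x) := \psi_k(x - o_k)$.
  Take the Poincar\'e bundle on $J(C_k) \times C_k$ which is trivial on $J(C_k) \times \{o_k\}$, and let $D_k$ be a divisor of its pullback along $\varphi_k \times \id$.
  Then $u_Z = \sum_k \psi_k \circ \varphi_k$.

  The restrictions of $\calO(D_k)$ to $\{0\} \times C_k$ and to $A \times \{o_k\}$ are trivial, so the class of $D_k$ lies in $\rmH^1(A) \otimes \rmH^1(C_k)$.
  Hence the class $z$ of $Z$ satisfies $z = z_1 = j(A) \cdot \delta_1$.
\end{proof}
The converse holds prime by prime, and only requires a cycle that resembles a multiple of $\delta_1$ modulo the given prime.
\begin{theorem} \label{thm:criterion}
  Let $p$ be a prime. Suppose that $z \in \rmH^{2g}(A \times A)$ is an algebraic class with the following properties:
  \begin{itemize}
   \item[i)] The endomorphism $z_1$ of $\rmH_1(A)$ is invertible modulo $p$.
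   \item[ii)] The class $z_2$ is congruent modulo $p$ to an element of $\Hdg^2(A) \otimes \Hdg^{2g-2}(A)$.
   \item[iii)] The class $z_i$ is divisible by $p$ for $3 \leq i \leq p$.
  \end{itemize}
  Then $p$ does not divide $j(A)$.
\end{theorem}
This is proved in Section \ref{sec:proof}.
\begin{corollary} \label{cor:split}
  The integers $j(A)$ and $s(A)$ have the same prime divisors. In particular, $A$ is split if and only if it is a direct factor of a product of Jacobians.
\end{corollary}
\begin{proof}
  If $p$ does not divide $s(A)$, then Theorem \ref{thm:criterion} applies to $z = s(A) \cdot \delta_1$. The other direction is contained in Lemma \ref{lemma:poincare}.
\end{proof}

\section{Divided powers and one-cycles} \label{sec:divided}

In this section, $B$ is a second abelian variety. Its cohomology ring is the exterior algebra on $\rmH^1(B)$. We regard it as a subring of $\rmH^*(B, \Q)$.
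\begin{lemma} \label{lemma:exp}
  Let $p$ be a prime, and let $x, x' \in \bigoplus_{i \geq 1} \rmH^{2i}(B)$.
  \begin{itemize}
   \item[i)] The class $\exp(x) = \sum_k x^k/k!$ is integral.
   \item[ii)] If $x \equiv x'$ modulo $p$, then $\exp(x) \equiv \exp(x')$ modulo $p$.
   \item[iii)] If $x = D D'$ with $D, D' \in \rmH^2(B)$, then $\exp(x)$ is congruent modulo $p$ to a polynomial in $x$ with integer coefficients.
  \end{itemize}
\end{lemma}
\begin{proof}
  Write $x$ as a sum of integer multiples $m_{\nu}$ of monomials in a basis of $\rmH^1(B)$.
  The $m_{\nu}$ commute and have square zero, so $\exp(x) = \prod_{\nu} (1 + m_{\nu})$. This proves (i).
  The same formula shows $\exp(px) \equiv 1$ modulo $p$, which implies (ii).

  In the situation of (iii), we have
  \begin{equation*}
    \frac{x^k}{k!} = k! \cdot \frac{D^k}{k!} \cdot \frac{(D')^k}{k!}.
  \end{equation*}
  By (i), this is divisible by $p$ for $k \geq p$. For $k < p$, it is congruent to $r_k x^k$, where $r_k \in \Z$ is an inverse of $k!$ modulo $p$.
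\end{proof}
A one-cycle $\gamma$ on $A \times B$ defines a bilinear form
\begin{equation*}
  \beta_{\gamma}: \rmH^1(A) \times \rmH^1(B) \longto \Z, \qquad (x, y) \mapsto \int_{\gamma} \pr_1^* x \wedge \pr_2^* y.
\end{equation*}
It depends only on the K\"unneth component of the class of $\gamma$ in $\rmH^{2g-1}(A) \otimes \rmH^{2 \dim B - 1}(B)$.
Recall that $\rmH_1(\Bhat) = \rmH^1(B)$.
\begin{lemma} \label{lemma:curves}
  There is a homomorphism $u: \Bhat \to A$ which factors through a product of Jacobians and satisfies
  \begin{equation*}
    x(u_* y) = \beta_{\gamma}(x, y) \qquad \text{for all } x \in \rmH^1(A), \ y \in \rmH_1(\Bhat).
  \end{equation*}
\end{lemma}
\begin{proof}
  The claim is additive in $\gamma$. So we may assume that $\gamma$ is the direct image of a smooth projective curve $C$ under a morphism $(f, h): C \to A \times B$.
  Consider the composition
  \begin{equation*}
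    \Bhat \xrightarrow{h^*} \Pic^0(C) = \Alb(C) \xrightarrow{f_*} A.
  \end{equation*}
  On first homology groups, it is given by $h^*$, followed by Poincar\'e duality on $C$, followed by $f_*$.
  Thus the image of $y$ pairs with $x$ to $\pm \int_C f^* x \wedge h^* y$, with a sign that does not depend on $x$ and $y$.
  We take for $u$ this composition or its negative.
\end{proof}

\section{Proof of Theorem \ref{thm:criterion}} \label{sec:proof}

Let $\calP$ be the normalized Poincar\'e bundle on $A \times \Ahat$. The Fourier transform
\begin{equation*}
  \calF: \rmH^*(A, \Q) \longto \rmH^*(\Ahat, \Q), \qquad x \mapsto \pr_{2*} \big( \pr_1^* x \cdot \ch(\calP) \big),
\end{equation*}
restricts to isomorphisms of lattices $\rmH^l(A) \to \rmH^{2g-l}(\Ahat)$, by \cite[Proposition 1]{beauville-fourier}. It maps Hodge classes to Hodge classes.
We denote its version relative to a first factor $A$ by
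\begin{equation*}
  \calF_A: \rmH^*(A \times A, \Q) \longto \rmH^*(A \times \Ahat, \Q), \qquad x \mapsto \pr_{13*} \big( \pr_{12}^* x \cdot \pr_{23}^* \ch(\calP) \big).
\end{equation*}
On each K\"unneth summand, $\calF_A$ agrees up to sign with $\id \otimes \calF$. Put
\begin{equation*}
  \zeta_i := \calF_A(z_i) \in \rmH^i(A) \otimes \rmH^i(\Ahat).
\end{equation*}
We will work in the subring
\begin{equation*}
  R := \bigoplus_{i \geq k} \rmH^i(A, \Q) \otimes \rmH^k(\Ahat, \Q) \subseteq \rmH^*(A \times \Ahat, \Q).
\end{equation*}
The summands with $i > k$ form an ideal in $R$. Therefore, the projection $\pi$ of $R$ onto the sum of the summands with $i = k$ is a ring homomorphism.
\begin{lemma} \label{lemma:chern}
  There is an element $\eta \in K_0(A \times \Ahat)$ whose total Chern class $c(\eta)$ lies in $R$ and satisfies
  \begin{equation} \label{eq:chern}
    \pi \big( c(\eta) \big) = \exp \Big( \sum_{i \geq 1} (-1)^{i-1} (i-1)! \, \zeta_i \Big).
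  \end{equation}
\end{lemma}
\begin{proof}
  Let $z$ be the class of $\sum_{\nu} m_{\nu} Z_{\nu}$, with subvarieties $Z_{\nu} \subseteq A \times A$ of codimension $g$. We put
  \begin{equation*}
    \xi := \sum_{\nu} m_{\nu} [\calO_{Z_{\nu}}] \in K_0(A \times A), \qquad
    \eta := (\pr_{13})_! \big( \pr_{12}^* \xi \otimes \pr_{23}^* \calP \big).
  \end{equation*}
  The relative tangent bundle of $\pr_{13}$ is trivial, so Grothendieck--Riemann--Roch gives $\ch(\eta) = \calF_A(\ch(\xi))$.

  The class $\ch(\xi)$ is the sum of $z$ and of terms of degree $> 2g$; see \cite[Chapter 15]{fulton}.
  Hence it has components in $\rmH^i \otimes \rmH^l$ only for $i + l \geq 2g$, and those with $i + l = 2g$ are the $z_i$.
  Since $\calF_A$ maps $\rmH^i \otimes \rmH^l$ to $\rmH^i \otimes \rmH^{2g-l}$, we obtain $\ch_i(\eta) \in R$ and $\pi(\ch_i(\eta)) = \zeta_i$ for all $i$.
  Now apply $\pi$ to Newton's identity
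  \begin{equation*}
    c(\eta) = \exp \Big( \sum_{i \geq 1} (-1)^{i-1} (i-1)! \, \ch_i(\eta) \Big). \qedhere
  \end{equation*}
\end{proof}
\begin{proof}[Proof of Theorem \ref{thm:criterion}]
  The classes $\zeta_i$ are integral. For $3 \leq i \leq p$, they are divisible by $p$ due to assumption (iii). For $i > p$, the factor $(i-1)!$ is divisible by $p$.
  Using Lemma \ref{lemma:exp}.ii, equation \eqref{eq:chern} thus yields
  \begin{equation*}
    \pi \big( c(\eta) \big) \equiv \exp(\zeta_1) \cdot \exp(-\zeta_2) \pmod p.
  \end{equation*}

  By assumption (ii) and the Lefschetz theorem on $(1,1)$-classes, $\zeta_2$ is congruent modulo $p$ to a sum of products $D \otimes D'$
  of divisor classes $D$ on $A$ and $D'$ on $\Ahat$. Lemma \ref{lemma:exp} provides an integral polynomial $w$ in these products with $w \equiv \exp(\zeta_2)$ modulo $p$.
  Note that $w \in R$ and $\pi(w) = w$. So $w \cdot c(\eta)$ is an algebraic class in $R$ with
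  \begin{equation*}
    \pi \big( w \cdot c(\eta) \big) \equiv \exp(\zeta_1) \pmod p.
  \end{equation*}
  Its part of degree $4g - 2$ is the class of a one-cycle $\gamma$ on $A \times \Ahat$.
  The component of this class in $\rmH^{2g-1}(A) \otimes \rmH^{2g-1}(\Ahat)$ is congruent to $\zeta_1^{2g-1}/(2g-1)!$ modulo $p$.

  Choose a basis $x_1, \ldots, x_{2g}$ of $\rmH^1(A)$, and write $\zeta_1 = \sum_{\nu} x_{\nu} \wedge y_{\nu}$ with $y_{\nu} \in \rmH^1(\Ahat)$.
  Assumption (i) says that the $y_{\nu}$ form a basis modulo $p$. Hence the integer
  \begin{equation*}
    \varepsilon := \int_{A \times \Ahat} \prod_{\nu} (x_{\nu} \wedge y_{\nu})
  \end{equation*}
  is prime to $p$. From the formula
  \begin{equation*}
    \frac{\zeta_1^{2g-1}}{(2g-1)!} = \sum_{\nu} \prod_{\mu \neq \nu} (x_{\mu} \wedge y_{\mu}),
  \end{equation*}
  we read off that $\beta_{\gamma}(x_{\mu}, y_{\nu})$ is congruent to $\varepsilon$ for $\mu = \nu$, and to $0$ otherwise.
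  So $\beta_{\gamma}$ is perfect modulo $p$.

  We apply Lemma \ref{lemma:curves} with $B = \Ahat$. The resulting endomorphism $u$ of $A$ is an isogeny of degree prime to $p$,
  and it factors through a product of Jacobians. As $\deg(u) \cdot \id_A$ factors through $u$, we conclude that $j(A)$ divides $\deg(u)$.
\end{proof}

\section{Universal zero-cycles} \label{sec:obstruction}

By a \emph{rationally connected fibration} over $A$, we mean a surjective morphism $f: X \to A$ from a smooth projective variety $X$
whose general fiber is rationally connected. Such a morphism identifies $\Alb(X)$ with $A$.
Examples are the Brauer--Severi schemes over $A$, i.\,e. the \'etale-locally trivial bundles of projective spaces, and their fiber products over $A$.

Given a cycle $\Gamma$ of dimension $g$ on $A \times X$, we write $u_{\Gamma} \in \End(A)$ for the endomorphism $u_Z$ with $Z = (\id \times f)_* \Gamma$.
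\begin{definition} \label{def:universal}
  The cycle $\Gamma$ is a \emph{universal zero-cycle} on $X$ if $u_{\Gamma} = \id_A$.
  We denote by $e(X) \geq 0$ the generator of the group of all $m \in \Z$ such that $m \cdot \id_A = u_{\Gamma}$ for some $\Gamma$.
\end{definition}
So $X$ has a universal zero-cycle if and only if $e(X) = 1$. Voisin's sufficient condition \cite{voisin-ab} takes the following form.
\begin{proposition} \label{prop:upper}
  For every rationally connected fibration $f: X \to A$, the integer $e(X)$ divides $j(A)$.
\end{proposition}
\begin{proof}
  We use the notation of Lemma \ref{lemma:poincare}. Composing the $\iota_k$ with translations does not change the class of $Z$.
  So we may assume that each $\iota_k(C_k)$ meets the open subset of $A$ over which $f$ is smooth with rationally connected fibers.
  A smooth projective rationally connected variety over the function field of a complex curve has a rational point \cite{GHS}.
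  Hence $\iota_k$ lifts to a morphism $\tilde{\iota}_k: C_k \to X$. The cycle $\Gamma := \sum_k (\id \times \tilde{\iota}_k)_* D_k$ has $u_{\Gamma} = j(A) \cdot \id_A$.
\end{proof}
\begin{theorem} \label{thm:all}
  For every abelian variety $A$, there is a fiber product $X$ of finitely many Brauer--Severi schemes over $A$ such that $e(X)$ and $j(A)$ have the same prime divisors.
\end{theorem}
Together with Corollary \ref{cor:split} and Proposition \ref{prop:upper}, this gives:
\begin{corollary} \label{cor:all}
  For every abelian variety $A$, the following are equivalent:
  \begin{itemize}
   \item[i)] $A$ is a direct factor of a product of Jacobians.
   \item[ii)] $A$ is split.
   \item[iii)] Every rationally connected fibration over $A$ has a universal zero-cycle.
   \item[iv)] Every fiber product of finitely many Brauer--Severi schemes over $A$ has a universal zero-cycle.
  \end{itemize}
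\end{corollary}

Now let $\theta \in \rmH^2(A)$ be a principal polarization, and let
\begin{equation*}
  \gamma_{\theta} := \frac{\theta^{g-1}}{(g-1)!} \in \Hdg^{2g-2}(A)
\end{equation*}
be the minimal curve class. We denote by $c(A)$ the least positive integer such that $c(A) \cdot \gamma_{\theta}$ is algebraic.
The alternating form
\begin{equation*}
  \langle x, y \rangle := \int_A x \wedge y \wedge \gamma_{\theta}
\end{equation*}
on $\rmH^1(A)$ is unimodular. We call $(A, \theta)$ \emph{Hodge generic} if its Hodge group is the full symplectic group of this form.
Then the Hodge classes on the powers of $A$ are the symplectic invariants; in particular, $\End(A) = \Z$.
A very general principally polarized abelian variety is Hodge generic; see \cite[Chapter 17]{BL} for these facts.
\begin{theorem} \label{thm:generic}
  Let $(A, \theta)$ be Hodge generic of dimension $g \geq 2$. Let $P \to A$ be a Brauer--Severi scheme whose class in $\Br(A)$ has order $n$.
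  Then $e(P)$ divides $\gcd(n, c(A))$, and these two integers have the same prime divisors.
  In particular, $P$ has a universal zero-cycle if and only if $n$ is prime to $c(A)$.
\end{theorem}
The proofs of Theorem \ref{thm:all} and Theorem \ref{thm:generic} are given in Section \ref{sec:brauer}.
\begin{corollary} \label{cor:very_general}
  Let $A$ be a very general principally polarized abelian variety of dimension $g \geq 4$, and let $P$ and $n$ be as above.
  \begin{itemize}
   \item[i)] If $n$ is even, then $P$ has no universal zero-cycle.
   \item[ii)] If $g$ is $4$ or $5$, then $e(P) = \gcd(n, 2)$.
  \end{itemize}
\end{corollary}
\begin{proof}
  According to \cite[Theorem 1.1]{EGFS}, the class of every curve on $A$ is an even multiple of $\gamma_{\theta}$. So $c(A)$ is even.
  For $g \leq 5$, a general principally polarized abelian variety is a Prym variety \cite{beauville-prym},
  and the Abel--Prym curve has class $2 \gamma_{\theta}$ \cite[Chapter 12]{BL}. So $c(A) = 2$ in the situation of (ii).
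\end{proof}
\begin{example} \label{ex:symbol}
  Let $n \geq 1$ and $x, y \in \rmH^1(A)$ be given. Embed $(\Z/n)^2$ into $\PGL_n(\C)$ by means of a cyclic permutation matrix
  and the diagonal matrix with entries $1, \omega, \ldots, \omega^{n-1}$, where $\omega$ is a primitive $n$-th root of unity. The representation
  \begin{equation*}
    \pi_1(A) \xrightarrow{(x, y)} (\Z/n)^2 \longto \PGL_n(\C)
  \end{equation*}
  defines a Brauer--Severi scheme $P_n(x, y)$ over $A$.

  Suppose that $n = 2$, and that $x$ and $y$ are linearly independent modulo $2$. Let $A' \to A$ be the corresponding isogeny of degree $4$. Then
  \begin{equation*}
    P_2(x, y) = (A' \times \PP^1)/(\Z/2)^2,
  \end{equation*}
  where the group acts on $\PP^1$ through $t \mapsto -t$ and $t \mapsto 1/t$.
  If $A$ is as in Corollary \ref{cor:very_general}, then $x \wedge y$ is not a multiple of $\theta$ modulo $2$.
  By the description of Brauer classes at the beginning of Section \ref{sec:brauer}, the class of this conic bundle therefore has order $2$.
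  So it has no universal zero-cycle.
\end{example}
\begin{remark}
  Hodge theory puts no obstruction in the way. Indeed, if $P$ has dimension $d$, then $\rmH^{2d-1}(P) \cong \rmH_1(P) \cong \rmH_1(A)$,
  so the identity of $\rmH_1(A)$ is an integral Hodge class in $\rmH^1(A) \otimes \rmH^{2d-1}(P)$. In Corollary \ref{cor:very_general}.i, this class is not algebraic.
  The bound $g \geq 4$ there is sharp, since principally polarized abelian varieties of smaller dimension are products of Jacobians.
\end{remark}
\begin{remark}
  For $A$ as in Theorem \ref{thm:generic}, it suffices to consider single Brauer--Severi schemes in Corollary \ref{cor:all}.iv.
  We do not know whether this is so for every $A$.
\end{remark}

\section{Brauer classes and correspondences} \label{sec:brauer}

We identify $\mu_n$ with $\Z/n$. For a smooth projective variety $X$, the Kummer sequence gives an exact sequence
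\begin{equation} \label{eq:kummer}
  \Pic(X) \xrightarrow{c_1} \rmH^2(X, \Z/n) \longto \Br(X)[n] \longto 0.
\end{equation}
Given $b \in \rmH^2(A)$, let $\alpha_n(b) \in \Br(A)$ denote the image of its reduction modulo $n$.
Since $\rmH^3(A)$ is torsionfree, every element of $\Br(A)[n]$ is of this form.

The two matrices in Example \ref{ex:symbol} have commutator $\omega^{\pm 1}$. So the class of the projective representation that they define generates
$\rmH^2((\Z/n)^2, \C^*) \cong \Z/n$, as does the cup product of the two projections $(\Z/n)^2 \to \Z/n$.
It follows that the Brauer class of $P_n(x, y)$ generates the same subgroup of $\Br(A)$ as $\alpha_n(x \wedge y)$.
\begin{lemma} \label{lemma:congruence}
  Let $f: X \to A$ be a rationally connected fibration with $f^* \alpha_n(b) = 0$.
  Let $\Gamma$ be a cycle of dimension $g$ on $A \times X$, and let $z$ be the class of $(\id \times f)_* \Gamma$. Then
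  \begin{equation*}
    z \cdot (1 \otimes b) \in \Hdg^{2g+2}(A \times A) + n \rmH^{2g+2}(A \times A).
  \end{equation*}
\end{lemma}
\begin{proof}
  By \eqref{eq:kummer}, we have $f^* b = c_1(L) + n h$ for a line bundle $L$ on $X$ and a class $h \in \rmH^2(X)$. The projection formula yields
  \begin{equation*}
    z \cdot (1 \otimes b) = (\id \times f)_* \big( [\Gamma] \cdot \pr_2^* c_1(L) \big) + n \, (\id \times f)_* \big( [\Gamma] \cdot \pr_2^* h \big),
  \end{equation*}
  and the first summand is algebraic.
\end{proof}
\begin{lemma} \label{lemma:hodge}
  Let $z \in \Hdg^{2g}(A \times A)$ be such that $z \cdot (1 \otimes b)$ is a Hodge class for all $b \in \rmH^2(A)$.
  Then $z_i = 0$ for $i \geq 3$, and $z_2 \in \Hdg^2(A) \otimes \Hdg^{2g-2}(A)$.
\end{lemma}
\begin{proof}
  By linearity, $z \cdot (1 \otimes b)$ has type $(g+1, g+1)$ for all $b \in \rmH^2(A, \C)$.
  If $b$ has type $(2, 0)$ or $(0, 2)$, then this product also has type $(g+2, g)$ or $(g, g+2)$, so it vanishes.

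  Write $z_i = \sum_{\nu} x_{\nu} \otimes v_{\nu}$, where the $x_{\nu}$ form a basis of $\rmH^i(A)$.
  Then each $v_{\nu} \in \rmH^{2g-i}(A)$ is annihilated by $\rmH^{2,0}(A)$ and by $\rmH^{0,2}(A)$. In the algebra
  \begin{equation*}
    \rmH^*(A, \C) = \Lambda^* \rmH^{1,0}(A) \otimes \Lambda^* \rmH^{0,1}(A),
  \end{equation*}
  the common annihilator of these two spaces is the sum of the $\rmH^{r,s}(A)$ with $r, s \geq g - 1$.
  Hence $v_{\nu} = 0$ if $i \geq 3$, and $v_{\nu}$ is a Hodge class if $i = 2$.

  In particular, $z_2 = \sum_{\mu} D_{\mu} \otimes \gamma_{\mu}$ with $D_{\mu} \in \rmH^2(A)$, where the $\gamma_{\mu}$ form a basis of $\Hdg^{2g-2}(A)$.
  Since $z_2$ is a Hodge class, so are the $D_{\mu}$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{thm:all}]
  Consider the homomorphism of finitely generated free abelian groups
  \begin{equation*}
    \Phi: \Hdg^{2g}(A \times A) \longto Q := \Hom \Big( \rmH^2(A), \frac{\rmH^{2g+2}(A \times A)}{\Hdg^{2g+2}(A \times A)} \Big)
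  \end{equation*}
  that sends $z$ to the map $b \mapsto z \cdot (1 \otimes b)$. Let $t$ be the order of the torsion subgroup of $\coker(\Phi)$, and put $n := t \cdot j(A)$.
  Choose a basis $x_1, \ldots, x_{2g}$ of $\rmH^1(A)$, and let $f: X \to A$ be the fiber product of the $P_n(x_{\mu}, x_{\nu})$ for $\mu < \nu$.
  The class of a Brauer--Severi scheme vanishes on its total space, so $f^* \alpha_n(b) = 0$ for all $b \in \rmH^2(A)$.

  Choose $\Gamma$ with $u_{\Gamma} = e(X) \cdot \id_A$, and let $z$ be the class of $(\id \times f)_* \Gamma$.
  Lemma \ref{lemma:congruence} shows $\Phi(z) = n q$ for some $q \in Q$.
  The image of $q$ in $\coker(\Phi)$ is torsion, so $t q = \Phi(z')$ for some $z' \in \Hdg^{2g}(A \times A)$.
  Thus Lemma \ref{lemma:hodge} applies to $z - j(A) \cdot z'$.

  Let $p$ be a prime divisor of $j(A)$. We have just seen that the algebraic class $z$ satisfies conditions (ii) and (iii) of Theorem \ref{thm:criterion}.
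  So it cannot satisfy condition (i). Since $z_1 = e(X) \cdot \delta_1$, this means that $p$ divides $e(X)$.
  Conversely, $e(X)$ divides $j(A)$ by Proposition \ref{prop:upper}.
\end{proof}

For the rest of this section, $\theta$ is a principal polarization on $A$. The following comparison is known; cf. \cite{BGF, voisin-ab}.
\begin{lemma} \label{lemma:jc}
  The integer $j(A)$ divides $c(A)$, and $c(A)$ divides $j(A)^2$.
\end{lemma}
\begin{proof}
  Let $\gamma$ be the image under the diagonal $A \to A \times A$ of a one-cycle of class $c(A) \cdot \gamma_{\theta}$. Then $\beta_{\gamma}$ is $c(A)$ times a unimodular form.
  So the homomorphism $u: \Ahat \to A$ of Lemma \ref{lemma:curves} is $c(A)$ times an isomorphism. This proves the first claim.

  Write $j(A) \cdot \id_A = \psi \circ \varphi$, with $\varphi: A \to J$ and $\psi: J \to A$ for a product of Jacobians $J$.
  The integral Hodge conjecture for one-cycles holds on $J$ by \cite[Theorem 1.2]{BGF}.
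  Hence $\varphi_* \gamma_{\theta}$ is algebraic, and so is $\psi_* \varphi_* \gamma_{\theta} = j(A)^2 \gamma_{\theta}$.
\end{proof}
Fix a prime $p$, and put $V := \rmH^1(A, \F_p)$, so $\rmH^i(A, \F_p) = \Lambda^i V$. The form $\langle \_, \_ \rangle$ is symplectic on $V$.
Let $\Lambda^2_0 \subseteq \Lambda^2 V$ be the kernel of the linear form $x \wedge y \mapsto \langle x, y \rangle$.
The reduction of $\theta$ is a nonzero $\Sp(V)$-invariant element of $\Lambda^2 V$, which we again denote by $\theta$.
\begin{lemma} \label{lemma:symplectic}
  Let $b \in \Lambda^2 V$ be an element that is not a multiple of $\theta$.
  \begin{itemize}
   \item[i)] The element $b$ is not invariant under $\Sp(V)$.
   \item[ii)] Let $W \subseteq \Lambda^2 V$ be an $\Sp(V)$-stable subspace that contains $\sigma b - b$ for all $\sigma \in \Sp(V)$.
    Then $W \supseteq \Lambda^2_0$, and $W \wedge V = \Lambda^3 V$.
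  \end{itemize}
\end{lemma}
\begin{proof}
  For $x \in V$, let $\tau_x \in \Sp(V)$ be the transvection $v \mapsto v + \langle x, v \rangle x$, and let $\iota_x: \Lambda^2 V \to V$ be the contraction
  $v \wedge v' \mapsto \langle x, v \rangle v' - \langle x, v' \rangle v$. A computation on decomposable elements gives
  \begin{equation*}
    \tau_x w - w = x \wedge \iota_x w \quad\text{and}\quad \langle x, \iota_x w \rangle = 0 \qquad \text{for all } w \in \Lambda^2 V.
  \end{equation*}
  If $w$ is fixed by all $\tau_x$, then every nonzero vector is an eigenvector of the endomorphism $x \mapsto \iota_x w$, which is therefore a scalar.
  This endomorphism determines $w$. So the elements fixed by all $\tau_x$ are just the multiples of $\theta$. This proves (i).

  It also shows that $W$ contains a nonzero element $x \wedge y$ with $\langle x, y \rangle = 0$, namely $\tau_x b - b$ for suitable $x$.
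  The group $\Sp(V)$ acts transitively on pairs of linearly independent orthogonal vectors. Hence $W$ contains $x \wedge y$ whenever $\langle x, y \rangle = 0$.

  Any linear form on $\Lambda^2 V$ can be written as $x \wedge y \mapsto \langle Tx, y \rangle$ with $T \in \End(V)$.
  If it vanishes on $W$, then $Tx \in (x^{\perp})^{\perp} = \F_p x$ for all $x$, so $T$ is a scalar. This proves $W \supseteq \Lambda^2_0$.
  Finally, every $3$-dimensional subspace of $V$ contains two linearly independent orthogonal vectors, so $W \wedge V = \Lambda^3 V$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{thm:generic}]
  Let $\alpha \in \Br(A)$ be the class of $f: P \to A$. The endomorphism $n \cdot \id_A$ acts as zero on $\rmH^2(A, \Z/n)$, so it annihilates $\alpha$.
  Hence it lifts to a rational map from $A$ to $P$, whose graph $\Gamma$ has $u_{\Gamma} = n \cdot \id_A$. Thus $e(P)$ divides $n$.
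  It divides $c(A)$ by Proposition \ref{prop:upper} and Lemma \ref{lemma:jc}.

  Now let $p$ be a prime that divides both $n$ and $c(A)$. Then $p$ divides $j(A)$, again by Lemma \ref{lemma:jc}.
  Write $(n/p) \alpha = \alpha_p(b)$ with $b \in \rmH^2(A)$. This class vanishes on $P$.
  It is nonzero on $A$, so the reduction of $b$ in $\Lambda^2 V$ is not a multiple of $\theta$.

  Choose $\Gamma$ with $u_{\Gamma} = e(P) \cdot \id_A$. Let $z$ be the class of $(\id \times f)_* \Gamma$, and let $\bar{z}$ be its reduction modulo $p$.
  The group $\Sp(\rmH^1(A))$ acts diagonally on the ring $\rmH^*(A \times A)$, and it fixes all Hodge classes because $A$ is Hodge generic.
  It maps onto $\Sp(V)$, since the latter is generated by transvections. Therefore, $\Sp(V)$ fixes $\bar{z}$,
  and by Lemma \ref{lemma:congruence} it also fixes $\bar{z} \cdot (1 \otimes b)$. It follows that Lemma \ref{lemma:symplectic}.ii applies to
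  \begin{equation*}
    W := \{ w \in \Lambda^2 V: \bar{z} \cdot (1 \otimes w) = 0 \}.
  \end{equation*}

  For $i \geq 3$, we get $\bar{z}_i \cdot (1 \otimes \Lambda^i V) = 0$. Since $\Lambda^{2g-i} V$ is dual to $\Lambda^i V$, this means $\bar{z}_i = 0$.
  For $i = 2$, we get $\bar{z}_2 \cdot (1 \otimes \Lambda^2_0) = 0$. The annihilator of $\Lambda^2_0$ in $\Lambda^{2g-2} V$ is the line spanned by $\gamma_{\theta}$,
  so $\bar{z}_2 = D \otimes \gamma_{\theta}$ for a unique $D \in \Lambda^2 V$.
  This element $D$ is invariant under $\Sp(V)$, and hence a multiple of $\theta$ by Lemma \ref{lemma:symplectic}.i.

  Thus $z$ satisfies conditions (ii) and (iii) of Theorem \ref{thm:criterion}. As $p$ divides $j(A)$, condition (i) fails for $z_1 = e(P) \cdot \delta_1$.
  So $p$ divides $e(P)$.
\end{proof}

\end{document}
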